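# Nonvanishing of Twists of Given Order for GL(n) over Function Fields

Claude

*Autonomous unpublished manuscript*

This paper concerns the twists $L(s,\pi\otimes\chi)$ of the standard L-function of a cuspidal automorphic representation $\pi$ of $GL(n)$, where $\chi$ runs through the Hecke characters of a fixed order $d$. The question is whether some twist is nonzero at a given point. For $d=2$ it is tied to Bessel models. Bump, Friedberg and Furusawa [BFF] showed that the Bessel periods of the Eisenstein series on $SO(2n+1)$ induced from $\pi$ are essentially the products $L(w,\pi)L(w,\pi\otimes\eta)$ with $\eta$ quadratic, and they proposed this as a route to nonvanishing when $n=3$. Quadratic twists are treated for $n=2$ in [Wa], [BFH1], [FH], and for $n=3$ in [BFH2]. For $n\ge4$ the double Dirichlet series behind this work has an infinite group of functional equations, and the method stops (see [HK], Section 1.4). For general $n$ there are results near the edge of the critical strip ([BR], [Lu], [CFH]). At the center, for general $\pi$ and with characters of all orders allowed, the largest rank reached is $n=4$, by Radziwiłł and Yang [RY].

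We answer the question for every $n$ when the ground field is a global function field, for every order $d$ that is not a power of the characteristic. The only obstruction is the sign of the functional equation, and when that sign forces a zero we obtain a simple one. We may treat finitely many representations and points at once, and prescribe $\chi$ at finitely many places. The constant field is fixed and arbitrary, and there is no hypothesis on $\pi$.

Over function fields the double Dirichlet series method gives results in low rank [FF]. Ulmer [Ul] proved nonvanishing in all ranks, under a tameness hypothesis, after a large extension of the constant field, and he raised the question for the original field. Homological stability gives Selmer statistics for quadratic twists of abelian varieties when the constant field is large ([EL], [LL]). Koymans, Pagano and Shusterman [KPS] have applied Smith's method to the case $n=1$.

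Our proof is $\ell$-adic, for a prime $\ell$ dividing $d$. From Smith [Sm] we take the idea that twists arranged in a cube satisfy congruences of high order, whose first discrepancy is a Frobenius symbol. The pigeonhole construction of pairs of primes goes back to Neukirch, and the use of Chevalley's theorem to remove obstructions goes back to Shafarevich (see [NSW], Chapter IX). Congruences among twists in group rings also appear in [KN], [OA] and [BT]. The pairing of Section 5 is a variant of the Cassels–Tate pairing (compare [Fl]). We need no assumption on the residual representation. The two main reasons are that we begin from a twist of minimal rank, and that for $\ell=2$ we make use of an auxiliary character of order four.

The problem over number fields is not settled here. Nor do we obtain a density of twists, or treat orders which are powers of the characteristic.

## 1. Notations and Statement of Results

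Let $F$ be the function field of a curve over $\mathbb F_q$, of characteristic $p$. Fix cuspidal automorphic representations $\pi_1,\dots,\pi_m$ of general linear groups over $F$, of any ranks, and complex numbers $s_1,\dots,s_m$. Fix also an integer $d\ge2$ which is not a power of $p$, a finite set $S$ of places, and a Hecke character $\chi_0$ with $\chi_0^d=1$. Call a Hecke character $\chi$ *admissible* if it has order exactly $d$ and $\chi_v=\chi_{0,v}$ for all $v\in S$.

**Theorem 1.1.** *Suppose $d>2$. Then there are infinitely many admissible $\chi$ such that $L(s_i,\pi_i\otimes\chi)\ne0$ for all $i$.*

Call a pair $(\pi,s_0)$ *symplectic* if the Langlands parameter of $\pi\otimes|\det|^{s_0-1/2}$ preserves a nondegenerate alternating form. For quadratic $\chi$, the function $L(s,\pi\otimes\chi)$ then has a functional equation centered at $s_0$, with sign $\epsilon(s_0,\pi\otimes\chi)=\pm1$. If $S$ contains the ramified places of $\pi$, this sign is the same for all admissible $\chi$. Indeed, if $\pi$ has rank $n$, the places outside $S$ contribute $\prod_{v\notin S}\chi_v(-1)^{n/2}=\prod_{v\in S}\chi_v(-1)^{n/2}$.

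**Theorem 1.2.** *Suppose $d=2$. Then there are infinitely many admissible $\chi$ such that for all $i$*

$$\operatorname{ord}_{s=s_i}L(s,\pi_i\otimes\chi)=\begin{cases}1&\text{if $(\pi_i,s_i)$ is symplectic and $\epsilon(s_i,\pi_i\otimes\chi)=-1$,}\\0&\text{otherwise.}\end{cases}$$

Both theorems come from a statement in Galois cohomology. Let $\mathcal G$ be the absolute Galois group of $F$. Write $G_v\subset\mathcal G$ for a decomposition group at $v$, and $G_\Sigma$ for the largest quotient of $\mathcal G$ unramified outside $\Sigma$. Let $\ell\ne p$ be a prime and $\zeta$ a primitive $\ell$-th root of unity. Put $\mathcal O=\mathbb Z_\ell[\zeta]$, $\varpi=\zeta-1$ and $E_0=\mathbb Q_\ell(\zeta)$. For a character $\chi:\mathcal G\to\mathbb Z/\ell$, let $M(\chi)$ denote the twist of an $\mathcal O[\mathcal G]$-module $M$ by $\zeta^\chi$.

Let $V$ be a continuous finite-dimensional representation of $\mathcal G$ over $E_0$, ramified at finitely many places, and let $V^*=\operatorname{Hom}(V,E_0(1))$. We assume:

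$$H^0(G_v,V(\chi))=H^0(G_v,V(\chi)^*)=0\quad\text{for all $v$ and all $\chi$;}\tag{1.1}$$

$$\text{some element $\sigma_0$ of the inertia group at a place $v_0$ acts on $V$ as the scalar $\zeta$.}\tag{1.2}$$

Put $h(\chi)=\dim H^1(G_\Sigma,V(\chi))$, where $\Sigma$ is any finite set containing the ramified places of $V(\chi)$.

**Theorem 1.3.** *Let $S$ be a finite set containing $v_0$. Suppose that $\chi$ minimizes $h$ among the characters $\mathcal G\to\mathbb Z/\ell$ which are trivial on $G_v$ for all $v\in S$. Let $a$ and $b$ be $1$-cocycles of some $G_\Sigma$ with values in $V(\chi)$ and $V(\chi)^*$, such that $a(\sigma_0)=b(\sigma_0)=0$. Then for all $g,g'$*

$$\begin{aligned}\langle a(g),b(g')\rangle&=0&&\text{if $\ell$ is odd,}\\ \langle a(g),b(g')\rangle+\langle a(g'),b(g)\rangle&=0&&\text{if $\ell=2$.}\end{aligned}$$

The proof of Theorem 1.3 occupies Sections 2 to 6. In Section 7 we deduce Theorems 1.1 and 1.2, together with the following consequences.

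**Corollary 1.4.** *Let $p$ be odd, let $\pi$ be cuspidal on $GL(n)$, and let $w_0\in\mathbb C$. There are infinitely many quadratic extensions of $F$, with prescribed completions above $S$, whose character $\eta$ has the following property. The product $L(w,\pi)L(w,\pi\otimes\eta)$ has the same order at $w_0$ as $L(w,\pi)$, except that the order is larger by one when $(\pi,w_0)$ is symplectic and $\epsilon(w_0,\pi\otimes\eta)=-1$.*

**Corollary 1.5.** *Let $p$ be odd, and let $A$ be an abelian variety over $F$ with $\operatorname{End}_F(A)=\mathbb Z$. Then infinitely many quadratic twists of $A$, with prescribed local behavior at $S$, have analytic rank at most one. If some quadratic twist has root number $+1$, then infinitely many have analytic rank zero, and these satisfy the full conjecture of Birch and Swinnerton-Dyer.*

## 2. Cochains and Polynomials

Let $\Sigma$ be a finite nonempty set of places. Let $M$ be an $\mathcal O[G_\Sigma]$-module which is finite, or free of finite rank over $\mathcal O$. Cohomology with compact supports is computed by

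$$C^i_c(\Sigma,M)=C^i(G_\Sigma,M)\oplus\bigoplus_{v\in\Sigma}C^{i-1}(G_v,M),\qquad\delta(a,(a_v))=(\delta a,(a|_{G_v}-\delta a_v)).$$

For a local cocycle $z$ we write $\partial z$ for the class of $(0,z)$. The cup products with a global cochain $b$ are

$$(a,a_v)\cup b=(a\cup b,\,a_v\cup b),\qquad b\cup(a,a_v)=(b\cup a,\,(-1)^{\deg b}\,b\cup a_v).$$

On cohomology these two products agree up to the usual sign.

We use Poitou–Tate duality in the following form ([Mi], Chapter II; [Ne], Chapter 5). For a finite module $A$ with trivial action there is an isomorphism $\int:H^3_c(\Sigma,A(1))\to A$ with $\int\partial z=\operatorname{inv}_vz$. For finite $M$, the cup product makes $H^i_c(\Sigma,M)$ dual to $H^{3-i}(G_\Sigma,M^\vee)$, where $M^\vee=\operatorname{Hom}(M,\mu_{\ell^\infty})$. If $P$ is a finite set of places disjoint from $\Sigma$, with residue fields $k_v$, there is an exact sequence

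$$\cdots\to H^i_c(\Sigma\cup P,M)\to H^i_c(\Sigma,M)\to\bigoplus_{v\in P}H^i(k_v,M)\xrightarrow{\ \partial\ }H^{i+1}_c(\Sigma\cup P,M)\to\cdots.\tag{2.1}$$

By (1.1), local duality and the local Euler characteristic formula, all local cohomology groups of $V(\chi)$ and $V(\chi)^*$ vanish. So $h(\chi)=\dim H^1_c(\Sigma,V(\chi))$, and this does not depend on $\Sigma$. Also, a cocycle in $V(\chi)$ or $V(\chi)^*$ which vanishes at $\sigma_0$ vanishes on all of $G_{v_0}$, provided $\chi$ is trivial on $G_{v_0}$.

Let $\Gamma$ be a finite set. For $e\in\{0,1\}^\Gamma$ and $I\subset\Gamma$ put $e^I=\prod_{\gamma\in I}e_\gamma$. Every function on $\{0,1\}^\Gamma$ with values in an abelian group is uniquely of the form $\sum e^Ic_I$, and each $c_I$ is an alternating sum of values of the function. Its *degree* is the largest $|I|$ with $c_I\ne0$.

**Lemma 2.1.** *Let $j$ and $D$ be given. There are constants $m_0\geq1$ and $C$, depending only on $\ell$, $j$ and $D$, such that the following hold for every map $P:\{0,1\}^\Gamma\to(\mathcal O/\varpi^j)^\nu$ of degree at most $D$.*

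1. *If $|\Gamma|$ is large enough in terms of $\ell,j,D,\nu$, then $P(e)=P(0)$ for some $e$ with exactly $m_0$ nonzero entries.*
2. *If $|\Gamma|>C\nu$, then $P(e)=P(0)$ for some $e\ne0$.*

*Proof.* For (1), take $m_0=\ell^jD!$. By Ramsey's theorem there is a subset of $m_0$ elements on which $c_I$ depends only on $|I|$. Since $\ell^j$ divides $\binom{m_0}{i}$ for $1\le i\le D$, the indicator function of this subset has the required property.

For (2), the equation $P(e)=P(0)$ amounts to at most $\ell\nu$ congruences $Q(e)\equiv0\pmod{\ell^a}$. Here $a\le j$, and $Q$ is integer valued, of degree at most $D$, with $Q(0)=0$. Such a congruence says that $\binom{Q(e)}{\ell^i}\equiv0\pmod\ell$ for all $i<a$, and this binomial coefficient has degree at most $\ell^iD$ in $e$. Let $f_1,f_2,\dots$ be the resulting $\mathbb F_\ell$-valued functions. If $0$ were their only common zero, then $\prod(1-f_i^{\ell-1})$ would be the indicator function of $0$, which has degree $|\Gamma|$. This bounds $|\Gamma|$ by a constant times $\nu$. ∎

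Below, a function of $e$ with values in an $\mathcal O$-module is called *polynomial* if for every $j$ its reduction modulo $\varpi^j$ has degree at most $D(j)$. Here $D(j)$ depends only on $j$ and $\ell$, and in particular not on $\Gamma$ or on the module. The property is preserved, with a larger function $D$, by sums, by products, by division by $\varpi$, and by inversion of $1+\varpi P$. We perform a fixed finite number of such operations, so one function $D$ serves throughout.

For the proof of Theorem 1.3 we replace $V$ by the minimizing twist. Thus

$$h(\chi)\ge h(0)\quad\text{whenever $\chi$ is trivial on $G_v$ for all $v\in S$.}\tag{2.2}$$

Fix a stable lattice $T\subset V$. Fix a finite set $S_0\supset S$ such that $V$, $a$ and $b$ are unramified outside $S_0$ and the ring of $S_0$-integers has trivial class group. Fix $c\ge1$ such that $\varpi^c$ kills the torsion of $H^2_c(S_0,T)$. For any module $M$ we write $\bar M=M/\varpi M$.

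## 3. Pairs of Auxiliary Places

Let $S'\supset S_0$ be finite. Let $\mathfrak M$ be a finite $\mathbb F_\ell[G_{S'}]$-module which contains the trivial module $\mathbb F_\ell$ and on which $\sigma_0$ acts trivially. Let $\mathcal R$ be the image of the group algebra in $\operatorname{End}(\mathfrak M)$.

Let $L$ be the extension of $F$ cut out by $\mathfrak M$ and $\mu_{\ell^2}$, and put $G=\operatorname{Gal}(L/F)$. Then $\sigma_0$ fixes $L$. Let $L'$ be the maximal abelian extension of $L$ of exponent $\ell^2$ which is unramified outside $S'$. Let $\Omega\supset L'$ be any finite Galois extension of $F$ unramified outside $S'$.

We identify $\mu_{\ell^2}$ with $\mathbb Z/\ell^2$ over $L$, and we write $u_v:G_v\to\mathbb Z/\ell$ for the unramified character which sends Frobenius to $1$.

**Lemma 3.1.** *Let $y_1,y_2,\dots$ be elements of $\mathcal G$ which fix $L'$. There are distinct places $v_j\notin S'$, decomposition groups $G_{v_j}$ whose Frobenius elements act on $\Omega$ as $\sigma_0y_j$, elements $\rho_j\in\mathcal R$, and characters $\tilde\varphi_j$ of the absolute Galois group of $L$ with values in $\mathbb Z/\ell^2$, with the following properties. Put*

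$$\varphi_j=\tilde\varphi_j\bmod\ell,\qquad\psi_j=\operatorname{Cor}\tilde\varphi_j,\qquad\theta_j(m)=\operatorname{Cor}(\varphi_jm)\quad(m\in\mathfrak M).$$

1. *The classes $\psi_j$ and $\theta_j(m)$ are unramified outside $S'\cup\{v_j\}$. Their restrictions to $G_w$, for $w\in S'$, do not depend on $j$.*
2. *Suppose that $i<j$ and $\rho_i=\rho_j$, and let $\chi=\psi_i-\psi_j\bmod\ell$. Then $\theta_i(m)-\theta_j(m)$ restricts to $\chi m$ on both $G_{v_i}$ and $G_{v_j}$. Moreover $\operatorname{inv}_{v_i}(u_{v_i}\cup\chi)=-\operatorname{inv}_{v_j}(u_{v_j}\cup\chi)\ne0$.*
3. *A cocycle of $G_{S'}$ with values in $\mathfrak M$ which vanishes at $\sigma_0$ vanishes on every $G_{v_j}$.*

*Proof.* The restriction to $L$ of a cocycle as in (3) is a homomorphism which factors through $\operatorname{Gal}(L'/L)$. This gives (3).

Let $\mathfrak v_0$ be the place of $L$ determined by $G_{v_0}$. Let $\xi$ be the local character at $\mathfrak v_0$ such that $(\xi,\eta)_{\mathfrak v_0}=-\eta(\sigma_0)$ for all local characters $\eta$. Since $\sigma_0$ lies in the inertia group, $\xi$ is unramified.

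Suppose that a place $\mathfrak v$ of $L$ outside $S'$ has Frobenius $\sigma_0$ on $L'$. By Poitou–Tate duality over $L$, there is a character $\tilde\varphi$ with the following properties. It is ramified only at $\mathfrak v$. It equals $\xi$ at $\mathfrak v_0$ and is trivial at the other places above $S'$. It satisfies $(\tilde\varphi,\eta)_{\mathfrak v}=\eta(\mathrm{Frob}_{\mathfrak v})$ for unramified $\eta$. Indeed, these local data are orthogonal to every character of $\operatorname{Gal}(L'/L)$. We take $\tilde\varphi_j$ to be such a character for a place $\mathfrak v_j$ above $v_j$. This gives (1).

Write $\varphi(\mathfrak v)$ for the value of $\varphi$ at Frobenius. We choose the places $\mathfrak v_j$ successively, with Frobenius $\sigma_0y_j$ on $\Omega$, so that

$$\varphi_i(g\mathfrak v_j)=\varphi_i(g\mathfrak v_i)\qquad(i<j,\ 1\ne g\in G).\tag{3.1}$$

The conjugates of $\varphi_1,\dots,\varphi_{j-1}$ are ramified at distinct places, at which $\Omega$ is unramified. They are therefore independent over $\Omega$, and Chebotarev's theorem allows this choice. Each $v_j$ splits completely in $L$.

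Apply Hilbert reciprocity to $\varphi_j$ and $g\varphi_i$. Only the places $\mathfrak v_j$ and $g\mathfrak v_i$ contribute. Whenever they are distinct we obtain

$$\varphi_i(g^{-1}\mathfrak v_j)=\kappa(g)\,\varphi_j(g\mathfrak v_i),$$

where $\kappa(g)\in\mathbb F_\ell^\times$ depends only on the action of $g$ on $\mu_\ell$. This holds in particular when $i=j$ and $g\ne1$. Together with (3.1) it gives $\varphi_j(g\mathfrak v_i)=\varphi_i(g\mathfrak v_i)$ for $i<j$ and $g\ne1$.

Put $\rho_j=\sum_{g\ne1}\varphi_j(g^{-1}\mathfrak v_j)\,g$ and $\varphi=\varphi_i-\varphi_j$. The restriction of $\operatorname{Cor}(\varphi m)$ to $L$ is $\sum_g(g\varphi)(gm)$. By the preceding identities this equals $\varphi m$ on $G_{v_i}$, and it equals $\varphi m+u_{v_j}(\rho_i-\rho_j)m$ on $G_{v_j}$. If $\rho_i=\rho_j$, then taking $m$ in the trivial submodule shows that $\chi=\varphi$ on both groups. Now (2) follows from this and from the normalization of $\tilde\varphi_i$ and $\tilde\varphi_j$. ∎

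In the situation of (2) we call $\gamma=\{v_i,v_j\}$ a *pair*. We write $\chi_\gamma$ for its character and $\psi_\gamma=\psi_i-\psi_j$ for the lift of $\chi_\gamma$ to $\mathbb Z/\ell^2$. Both are unramified outside $\gamma$ and trivial on $G_w$ for all $w\in S'$. By the pigeonhole principle, a pair occurs among the first $|\mathcal R|+1$ places.

Let $M$ be a $G_{S'}$-module on which $\sigma_0$ acts as $\zeta$. Assume that $M$ is free over $\mathcal O$, or over $\mathcal O/\varpi^N$ with $N\ge2$. Let $\Gamma$ be a finite set of disjoint pairs outside $S'$, let $P$ be their union, and put $\Sigma=S'\cup P$. We say that $\Gamma$ is *adapted* to $(S',M)$ if the following three conditions hold.

- **(A1)** For $v\in P$, the group $G_v$ fixes $\mu_{\ell^2}$ and acts on $M/\varpi^2M$ by $\zeta^{u_v}$. Every class in $H^1(G_{S'},\bar M)$ which is trivial on $G_{v_0}$ is trivial on $G_v$.
- **(A2)** Each $\chi_\gamma$ is trivial on $G_w$ for all $w\in\Sigma\setminus\gamma$.
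- **(A3)** For each $\gamma$ and each $m$ in $\bar M$ (respectively $\bar M^\vee$), some class in $H^1(G_\Sigma,\bar M)$ (respectively $H^1(G_\Sigma,\bar M^\vee)$) restricts to $\chi_\gamma m$ at the two places of $\gamma$ and to zero at the other places of $\Sigma$.

Suppose that we construct pairs one after another by Lemma 3.1, each time adjoining the earlier pairs to $S'$. Suppose that $\bar M$ and $\bar M^\vee$ are direct summands of $\mathfrak M$, that $\Omega$ splits $M/\varpi^2M$, and that the $y_j$ act trivially on $M/\varpi^2M$. Then the resulting set is adapted to $(S',M)$. Indeed, part (1) of the Lemma gives the required vanishing at earlier places, and part (3) gives it at later ones.

**Convention.** From now on all pairs are constructed in this way, with $T$ always among the modules $M$ taken into account, and with $S'$ containing $S_0$ and all pairs retained so far. Thus the pairs under consideration always form a set adapted to $(S_0,T)$.

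## 4. Twisting by an Adapted Set of Pairs

Let $\Gamma$ be adapted to $(S',M)$. For $e\in\{0,1\}^\Gamma$ put $\chi_e=\sum e_\gamma\chi_\gamma$. The groups $C^i=C_c^i(\Sigma,M(\chi_e))$ do not depend on $e$, but the differential $\delta_e$ does. It is polynomial in $e$ and congruent to $\delta_0$ modulo $\varpi$, because

$$\zeta^{\chi_e}=\prod_\gamma\bigl(1+e_\gamma(\zeta^{\chi_\gamma}-1)\bigr).$$

Put $W=\bar M^P$ and $\nu_i=\dim H^i_c(S',\bar M)$. The next result shows that the effect of twisting is governed by objects whose size does not depend on $\Gamma$.

**Proposition 4.1.**

1. *Suppose that $M$ is free over $\mathcal O$. There is a polynomial $\nu_2\times\nu_1$ matrix $f(e)$ over $\mathcal O$ such that $H^1_c(\Sigma,M(\chi_e))\cong\ker f(e)$. The torsion of $H^2_c(\Sigma,M(\chi_e))$ is isomorphic to the direct sum of $W$ and the torsion of $\operatorname{coker}f(e)$.*
2. *Suppose that $M$ is free over $R=\mathcal O/\varpi^N$. Let $z_e\in C^2$ be polynomial in $e$, with $z_0=0$ and $\delta_ez_e=0$. Suppose that each $z_e$ is a coboundary modulo $\varpi$. Then there is a polynomial map $\tau$ with values in $R^{\nu_2}$, with $\tau(0)=0$, such that $z_e=\delta_e(\xi,(w_v))$ for some $(\xi,(w_v))$ whenever $\tau(e)=0$. If moreover $z_e\equiv0\pmod\varpi$, we may take $\xi\equiv0$, and $w_v\equiv0$ for $v\in S'$.*

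*Proof.* By (A1), the map $H^1_c(S',\bar M)\to\bigoplus_{v\in P}H^1(k_v,\bar M)$ in (2.1) is zero. We therefore have injections

$$W\to H^1_c(\Sigma,\bar M),\quad w\mapsto(0,(w_v)),\qquad\qquad\partial_u:W\to H^2_c(\Sigma,\bar M),\quad w\mapsto\sum_v\partial(u_vw_v).$$

Their cokernels have dimensions $\nu_1$ and $\nu_2$.

We first pass to a finite complex. Write $C^i/\varpi=B^i\oplus H^i\oplus E^i$, where $B^i$ is the space of coboundaries, $B^i\oplus H^i$ is the space of cocycles, and $H^1$ contains the cochains $(0,(w_v))$ for $w\in W$. Lift this to a decomposition of $C^i$, keeping the same letters. This is possible because $C^i$ is free over $R$, or complete and torsion free over $\mathcal O$.

The component $E^i\to B^{i+1}$ of $\delta_e$ is invertible. Let $\kappa_e:C^{i+1}\to E^i$ be the projection to $B^{i+1}$ followed by the inverse of this component. Put

$$\iota_e=(1-\kappa_e\delta_e)|_H,\qquad\pi_e=\operatorname{pr}_H(1-\delta_e\kappa_e),\qquad\delta'_e=\operatorname{pr}_H\delta_e\iota_e.$$

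All these maps are polynomial. The image of $\iota_e$ consists of the elements $x$ such that both $x$ and $\delta_ex$ have zero $B$-component. It follows that $\iota_e:(H,\delta'_e)\to(C,\delta_e)$ is a quasi-isomorphism, and that every cocycle $z$ satisfies

$$z=\delta_e\kappa_ez+\iota_e\pi_ez.\tag{4.1}$$

The map $\delta'_e$ is divisible by $\varpi$, and $\varpi^{-1}\delta_e'$ reduces to the Bockstein map of $(C,\delta_e)$.

By (A1) and (A2), the Bockstein sends $w\in W$ to

$$-\partial_u(w)-\sum_\gamma e_\gamma\sum_{v\in\gamma}\partial(\chi_\gamma w_v).\tag{4.2}$$

Let $W_+\subset W$ consist of the vectors whose two components agree on each pair. By (A3), the second term of (4.2) vanishes for $w\in W_+$.

Choose the classes in (A3) for $\bar M^\vee$ linearly in $m$. Pairing with them defines a map $\lambda:H^2_c(\Sigma,\bar M)\to\bar M^\Gamma$. By Lemma 3.1 (2), the composite $\lambda\partial_u$ is surjective with kernel $W_+$. Also $\lambda$ kills the second term of (4.2), since $\chi_\gamma\cup\chi_\gamma=0$ over a local field containing $\mu_{\ell^2}$.

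Choose a left inverse $\operatorname{pr}$ of $\partial_u$ such that $\lambda\partial_u\operatorname{pr}=\lambda$. Applying $\operatorname{pr}$ to (4.2) gives $-(1+\Xi_e)w$, where $\Xi_e$ is linear in $e$, kills $W_+$, and has image in $W_+$. Hence $\Xi_e^2=0$.

Now decompose $H^1$ into a lift of $W$ and a complement. Decompose $H^2$ into lifts of $\partial_u W$ and $\ker\operatorname{pr}$. Then

$$\delta'_e|_{H^1}=\varpi\begin{pmatrix}X_{11}&X_{12}\\X_{21}&X_{22}\end{pmatrix},\qquad X_{11}\equiv-(1+\Xi_e)\pmod\varpi.$$

So $X_{11}$ is invertible, and its inverse is polynomial. Since $H^0=0$, part (1) holds with $f(e)=\varpi(X_{22}-X_{21}X_{11}^{-1}X_{12})$.

In part (2) we have $\pi_ez_e=\varpi(z',z'')$, with $z'$ and $z''$ polynomial and zero at $e=0$. Put $\tilde w=X_{11}^{-1}z'$ and $\tau(e)=\varpi(z''-X_{21}\tilde w)$. If $\tau(e)=0$, then $\pi_ez_e=\delta'_e\tilde w$, and (4.1) gives $z_e=\delta_e(\kappa_ez_e+\iota_e\tilde w)$. Modulo $\varpi$, the cochain $\iota_e\tilde w$ has nonzero components only at the places of $P$. This proves the last assertion. ∎

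Now let $\Gamma$ be adapted to $(S_0,T)$, and let $f$ be the corresponding matrix. Call $\chi_e$ *good* if $h(\chi_e)=h(0)$ and $\varpi^c$ kills the torsion of $H^2_c(\Sigma,T(\chi_e))$.

**Lemma 4.2.**

1. *Goodness of $\chi_e$ is unaffected by adding or removing pairs with $e_\gamma=0$. In particular the trivial character is good.*
2. *If $\chi_e$ is good and $f(e')\equiv f(e)\pmod{\varpi^{c+1}}$, then $\chi_{e'}$ is good.*

*Proof.* By (2.1), removing such pairs divides $H^2_c(\Sigma,T(\chi_e))$ by the image of a sum of groups $H^1(k_v,T)=\bar T$. This image is killed by $\varpi$, and it injects modulo $\varpi$ because $\partial_u$ is injective. So it is a direct summand, and (1) follows.

For (2), the two matrices have the same number of elementary divisors dividing $\varpi^c$. This number is the rank of $f(e)$. By (2.2), the rank of $f(e')$ is no larger. So the ranks are equal, and all nonzero elementary divisors of $f(e')$ divide $\varpi^c$. ∎

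For a character $\chi$ put $[\chi]=(\zeta^\chi-1)/\varpi$. This is an $\mathcal O$-valued function congruent to $\chi$ modulo $\varpi$. Let $\mathcal G$ act on $\mathcal O[x]/(x^2-\varpi x)$ through multiplication by $1+x[\chi]$. The specializations $x\mapsto0$ and $x\mapsto\varpi$ give $\mathcal O$ and $\mathcal O(\chi)$.

**Proposition 4.3.** *Let $S'$ contain $S_0$ and the pairs chosen so far, and let $\mathcal E$ be a finite set of good characters made from these pairs. Let $M$ be a $G_{S'}$-module, free over $R=\mathcal O/\varpi^N$ with $N\geq2$, on which $\sigma_0$ acts as $\zeta$. Let $\alpha$ be a cocycle of $G_{S'}$ in $M$ which vanishes on $G_{v_0}$. Then there are $m_0$ further pairs, with $m_0$ depending only on $\ell$, $N$ and $c$, such that the sum $\chi$ of their characters has the following properties. Let $S''$ be the union of $S'$ and these pairs.*

1. *The character $\chi'+\chi$ is good for every $\chi'\in\mathcal E$.*
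2. *The cocycle $\alpha$ vanishes on $G_v$ for $v\in S''\setminus S'$.*
3. *There is a cocycle $\alpha+x\xi$ of $G_{S''}$ in $M\otimes\mathcal O[x]/(x^2-\varpi x)$ whose restriction to $G_v$ is $\alpha+\delta(xw_v)$ for each $v\in S''$, with $w_v\in M$ and $w_{v_0}=0$.*

*Proof.* Let $M^+=\bar M\oplus\mathbb F_\ell\,m^+$, with the action $gm^+=m^++\alpha(g)$. We construct a large set $\Gamma$ of pairs adapted to $(S',M)$. In doing so we include $M^+$ in $\mathfrak M$, take all $y_j=1$, and take $\Omega$ so large that the action on $M$ and the cocycle $\alpha$ factor through it. Then (2) holds.

Represent each $\theta_j(m^+)$ by a cocycle. There are only finitely many possibilities for its restrictions to the decomposition groups of the places already in use. So we may choose each pair $\gamma=\{v_i,v_j\}$ such that the two cocycles have the same restrictions. Write their difference as $\theta'+\chi_\gamma m^+$, with $\theta'$ valued in $\bar M$. By Lemma 3.1, $\theta'$ vanishes on $G_v$ for every $v\in\Sigma$.

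The cocycle relation gives $\delta\theta'=-\alpha\cup\chi_\gamma$. The pointwise product $\chi_\gamma\alpha$ also vanishes on every $G_v$ with $v\in\Sigma$, and its coboundary is $-\chi_\gamma\cup\alpha-\alpha\cup\chi_\gamma$. Hence

$$(\chi_\gamma\cup\alpha,0)=\delta(\theta'-\chi_\gamma\alpha,0)\quad\text{in }C_c^2(\Sigma,\bar M).$$

The cochain $z_e=-([\chi_e]\cup\alpha,0)$ is a cocycle for $\delta_e$. By what we have just shown, it satisfies the hypotheses of Proposition 4.1 (2), and we obtain a map $\tau$.

Apply Lemma 2.1 (1) to $\tau$, together with the matrices $f$ modulo $\varpi^{c+1}$ attached to the characters $\chi'+\chi_e$ for $\chi'\in\mathcal E$. The number of entries involved does not depend on $\Gamma$. We obtain $e$ with $m_0$ nonzero entries such that $\tau(e)=0$ and these matrices are unchanged. Lemma 4.2 then gives (1) for $\chi=\chi_e$.

The equation $z_e=\delta_e(\xi,(w_v))$ says that $\alpha+x\xi$ is a cocycle, with local restrictions $\alpha+\delta(xw_v)$. Subtracting a global coboundary, we may assume that $w_{v_0}=0$. At the pairs with $e_\gamma=0$ this cocycle is locally a coboundary, hence unramified, and we discard those pairs. ∎

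We now iterate. Put

$$\Lambda=\mathcal O[x_1,\dots,x_r]/(x_i^2-\varpi x_i),\qquad\mathfrak J=(x_1,\dots,x_r).$$

The products $x_I=\prod_{i\in I}x_i$ form a basis of $\Lambda$. We regard $\Lambda$ as a ring of functions on $\{0,1\}^r$ by setting $x_i(e)=\varpi e_i$.

Apply Proposition 4.3 $r$ times, enlarging $S'$, $M$, $\alpha$ and $\mathcal E$ at each step. We obtain characters $\chi_1,\dots,\chi_r$, a set $S^{(r)}$ with $|S^{(r)}|=|S'|+2m_0r$, and a cocycle $\alpha^{(r)}$ of $G_{S^{(r)}}$ in $M\otimes\Lambda$. All the characters $\chi'+\sum e_i\chi_i$ with $\chi'\in\mathcal E$ and $e\in\{0,1\}^r$ are good. Furthermore

$$\alpha^{(r)}\equiv\alpha\pmod{\mathfrak J},\qquad\alpha^{(r)}|_{G_v}=\alpha|_{G_v}+\delta w_v\quad\text{with }w_v\in\mathfrak J(M\otimes\Lambda),\quad w_{v_0}=0,\tag{4.3}$$

for all $v\in S^{(r)}$. The $\chi_i$ are trivial at the places of $S'$, and $\alpha$ vanishes at the other places of $S^{(r)}$.

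## 5. The Pairing

Assume from now until the end of Section 6 that the conclusion of Theorem 1.3 fails for $a$ and $b$. After scaling, these cocycles take values in $T$ and $T^*=\operatorname{Hom}(T,\mathcal O(1))$.

Let $\mathcal O$ act on $T^*$ through the conjugation $\zeta\mapsto\zeta^{-1}$. Then $\sigma_0$ acts on $T\oplus T^*$ as $\zeta$, the twist $T^*(\chi)$ is dual to $T(\chi)$, and $\langle\ ,\ \rangle$ is sesquilinear. Put $\alpha_0=(a,b)$, and let $M_0\subset T\oplus T^*$ be the $\mathbb Z_\ell$-span of its values. This is a Galois submodule, and hence an $\mathcal O$-submodule.

Let $K\ge2$, $N=2K$ and $R=\mathcal O/\varpi^N$. Suppose we are given a finite set $S_1\supset S_0$, a $G_{S_1}$-module $M_1$ free over $R$, and a cocycle $\alpha_1$ of $G_{S_1}$ in $M_1$. Let $\Sigma$ be the union of $S_1$ and some further pairs, and let $\chi$ be a sum of characters of distinct such pairs.

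An *approximation* for $\chi$ consists of a cochain $\alpha'\in C^1(G_\Sigma,M_1(\chi))$ and local cocycles $a_v\in Z^1(G_v,M_1(\chi))$ for $v\in\Sigma$, subject to two conditions. First, $a_v$ is cohomologous to $\alpha_1$ if $v\in S_1$, and to zero otherwise. Second, the cocycle

$$\Delta=\bigl(\delta\alpha',\,(\alpha'|_{G_v}-a_v)\bigr)\in C_c^2(\Sigma,M_1(\chi))$$

is divisible by $\varpi^K$.

Let $\beta:M_1\times M_1\to R(1)$ be a Galois equivariant sesquilinear form. Then $\beta(\Delta\cup\alpha')$ is a cocycle, since its coboundary $\beta(\Delta\cup\delta\alpha')$ is divisible by $\varpi^{2K}$. We put

$$\mathcal P_\beta(\alpha')=\int\beta(\Delta\cup\alpha')\in R.$$

**Proposition 5.1.** *There is a constant $c_1$ such that for every $K\geq2$ one can choose $S_1$, $M_1$, $\alpha_1$, $\beta$ and a finite set $\mathcal E$ of good characters with the following properties.*

1. *The element $\sigma_0$ acts on $M_1$ as $\zeta$. The cocycle $\alpha_1$ vanishes on $G_{v_0}$, and its values generate $M_1$ as a group.*
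2. *For some sign $\omega=\pm1$, the form $\beta(m,m')+\omega\beta(m',m)$ is not identically zero modulo $\varpi$.*
3. *If $\chi'+\chi$ is good for all $\chi'\in\mathcal E$, then $\varpi^{c_1}\mathcal P_\beta(\alpha')=0$ for every approximation for $\chi$.*

The proof uses three lemmas.

**Lemma 5.2.** *Let $S_1$ be the union of $S_0$, some pairs, and a set $Q$ of other places. Let $\chi'$ be made from those pairs, and suppose that $\chi'+\chi$ is good. Let $\beta$ be the pullback of $\langle\ ,\ \rangle$ under equivariant maps from $M_1$ to $T(\chi')/\varpi^N$ and $T^*(\chi')/\varpi^N$. Suppose that the two images of $\alpha_1$ are locally cohomologous to $a$ and $b$ at the places of $S_0$, locally trivial at the pairs, and unramified at $Q$. Then $\varpi^c\mathcal P_\beta(\alpha')=0$.*

*Proof.* Put $T'=T(\chi'+\chi)$, and let $a'$ and $b'$ be the two images of $\alpha'$. The image of each $a_v$ lifts to a cocycle with values in $T'$. Lift $a'$ to a cochain with values in $T'$. Then the image of $\Delta$ lifts to $\varpi^Kz$, where $z$ is a cocycle in $C_c^2(\Sigma,T')$.

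The class of $z$ is torsion, because $\varpi^Kz$ is cohomologous to a sum of classes $\partial(\,\cdot\,)$ and the local cohomology groups of $T'$ are finite. By goodness, $\varpi^cz$ vanishes in $H^2_c(\Sigma\setminus Q,T')$. By (2.1) it is therefore a sum of classes $\partial(z_v)$, with $v\in Q$ and $z_v$ unramified.

Modulo $\varpi^K$, the cochain $b'$ is a cocycle which is unramified at $Q$. So it is orthogonal to $\varpi^cz$. Since $\mathcal P_\beta(\alpha')=\varpi^K\int z\cup b'$, the Lemma follows. ∎

**Lemma 5.3.** *Let $\ell=2$, and put $\beta^t(m,m')=\beta(m',m)$. Then $\mathcal P_\beta(\alpha')=\mathcal P_{\beta^t}(\alpha')$.*

*Proof.* Form all products using $\beta$. The local components of $\Delta$ are divisible by $2^K$, so their products with each other vanish. A direct computation then gives

$$\delta(\alpha'\cup\alpha',0)=\Delta\cup\alpha'-\alpha'\cup\Delta+\bigl(0,(a_v\cup a_v)\bigr).$$

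The last term has integral $\sum_{v\in S_1}\operatorname{inv}_v(\alpha_1\cup\alpha_1)$, which is zero by reciprocity. Finally $\int\beta(\alpha'\cup\Delta)=\int\beta^t(\Delta\cup\alpha')$. This follows from the commutativity of the cup product, applied to the cocycles $\alpha'$ and $2^{-K}\Delta$ modulo $2^K$. ∎

**Lemma 5.4.** *Let $\ell=2$. There are a good character $\chi_*$, a lift $\psi:\mathcal G\to\mathbb Z/4$ of $\chi_*$ which is trivial on $G_v$ for $v\in S_0$, and a set $S_1$ as in Lemma 5.2, with the following property. Let $\mathcal G$ act on $R[t]/(t^4-1)$ by $t^\psi$. Then $\alpha_0$ lifts to a cocycle $\alpha_1$ of $G_{S_1}$ in*

$$M_1=M_0\otimes R[t]/(t^4-1)$$

*which vanishes on $G_{v_0}$. Its specializations at $t=\pm1$ are locally cohomologous to $\alpha_0$ at $S_0$, locally trivial at the pairs, and unramified at $Q$. Some element of $\mathcal G$ acts on $M_1$ as $t$.*

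*Proof.* Construct $\alpha^{(r)}$ as in (4.3), starting from $M_0/2^N$ and $\alpha_0$, with $r>|H^2_c(S_0,\bar M_0)|$. Here $\Lambda$ is the group ring of $(\mathbb Z/2)^r$, with generators $t_i=1+x_i$. Each $\chi_i$ lifts to a character $\psi_i:\mathcal G\to\mathbb Z/4$, namely the sum of the $\psi_\gamma$ over the pairs of $\chi_i$. Let $\mathcal G$ act on $\tilde\Lambda=R[t_1,\dots,t_r]/(t_i^4-1)$ by $\prod t_i^{\psi_i}$.

Let $\tilde A\to A$ be a surjection of $\tilde\Lambda$-algebras with kernel $\mathfrak k$, where $A$ is a $\Lambda$-algebra. Lift the images of $\alpha^{(r)}$ and $w_v$ to a cochain $\tilde\alpha$ and elements $\tilde w_v$ over $\tilde A$, with $\tilde w_{v_0}=0$. At each $v\in S^{(r)}$, either all the $\psi_i$ are trivial or $\alpha_0$ vanishes. So $\alpha_0+\delta\tilde w_v$ is a local cocycle lifting $\alpha^{(r)}$. The class of

$$\bigl(\delta\tilde\alpha,\ (\tilde\alpha|_{G_v}-\alpha_0-\delta\tilde w_v)\bigr)\quad\text{in }H^2_c(S^{(r)},M_0\otimes\mathfrak k)$$

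is the obstruction to a global lift with these local components. It is natural in $\tilde A\to A$.

First take $\tilde A=\mathbb F_2[x_1,\dots,x_r]/(x_1,\dots,x_r)^3$ and $A=\tilde A/(x_1^2,\dots,x_r^2)$. The obstruction has the form $\sum o_ix_i^2$. Choose $i\ne j$ such that $o_i$ and $o_j$ have the same image in $H^2_c(S_0,\bar M_0)$. Put $\psi=\psi_i+\psi_j$ and $\chi_*=\chi_i+\chi_j$. Specialize $t_i$ and $t_j$ to $t=1+x$, and the other generators to $1$. The obstruction for $\mathbb F_2[x]/(x^3)\to\mathbb F_2[x]/(x^2)$ is then $o_i+o_j$, and its image in $H^2_c(S_0,\bar M_0)$ is zero.

Next let $o$ be the obstruction for $R[t]/(t^4-1)\to R[t]/(t^2-1)$, and put $Z=M_0\otimes\mathfrak k$. Under the map $Z\to Z/(t-1)Z=\bar M_0$, the class $o$ goes to $o_i+o_j$.

We claim that $o$ is orthogonal to every class $y\in H^1(G_{S^{(r)}},Z^\vee)$ which is locally trivial at all places other than $v_0$. Let $L_1$ be the field cut out by $M_0/2^N$ and $\mu_{2^N}$. It is unramified outside $S_0$. The character $\psi$ is totally ramified at any place $v$ of a pair of $\chi_i$. So the group cut out by $L_1$ and $\psi$ is $\operatorname{Gal}(L_1/F)\times\mathbb Z/4$. Its second factor is generated by an inertia element $\sigma$ at $v$, which acts as $t$.

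By Chebotarev's theorem, $y$ is inflated from this product. Since $y$ is trivial at $v$, we may assume that $y(\sigma)=0$. As $\sigma$ is central, $y$ then factors through $\operatorname{Gal}(L_1/F)$ and takes values in the $t$-invariants $\bar M_0^\vee$ of $Z^\vee$. Thus its pairing with $o$ depends only on the image of $o_i+o_j$ in $H^2_c(S_0,\bar M_0)$. This proves the claim.

Choose a finite set $Q$ disjoint from $S^{(r)}$ and large enough that a class in the finite group $H^1(G_{S^{(r)}},Z^\vee)$ which is trivial at $Q$ is trivial at every place outside $S^{(r)}$. Put $S_1=S^{(r)}\cup Q$. Form the obstruction on $S_1$, using unramified local lifts at $Q$. By the claim, it is orthogonal to all classes in $H^1(G_{S_1},Z^\vee)$ which are trivial on $S_1\setminus\{v_0\}$. By duality it is a sum of classes $\partial(z_v)$ with $v\ne v_0$.

After we alter the local lifts at these places, the obstruction vanishes. We obtain a lift $\alpha_1$ of the specialization of $\alpha^{(r)}$ to $R[t]/(t^2-1)$, and we may normalize it to vanish on $G_{v_0}$. The assertions about $t=\pm1$ follow from (4.3). ∎

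*Proof of Proposition 5.1.* Suppose first that $\ell$ is odd. By assumption, the form $\langle m_T,m'_{T^*}\rangle$ on $M_0$ is nonzero. Let $\varpi^j$ generate the ideal of its values. Take $S_1=S_0$, $M_1=M_0/\varpi^N$, $\alpha_1=\alpha_0$ and $\mathcal E=\{0\}$, and let $\beta$ be this form divided by $\varpi^j$. Since $\beta$ is nonzero modulo $\varpi$ and $\ell$ is odd, (2) holds for at least one sign. Lemma 5.2 gives (3) with $c_1=c+j$.

Now suppose that $\ell=2$. By assumption, the symmetric form $\langle m_T,m'_{T^*}\rangle+\langle m'_T,m_{T^*}\rangle$ on $M_0$ is nonzero. Write it as $2^jB$, where $B$ is integral and nonzero modulo $2$. Take $S_1$, $M_1$ and $\alpha_1$ from Lemma 5.4, and take $\mathcal E=\{0,\chi_*\}$. The group generated by the values of $\alpha_1$ is stable under $\mathcal G$, hence under $t$, and it maps onto $M_1/(t-1)M_1$. So (1) follows from Nakayama's lemma.

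Define

$$\beta(m\otimes t^i,\,m'\otimes t^{i'})=\begin{cases}B(m,m')&\text{if }i-i'\equiv1\pmod4,\\0&\text{otherwise.}\end{cases}$$

This form is equivariant. The form $\beta+\beta^t$ takes the value $B(m,m')$ when $i-i'$ is odd and the value $0$ when $i-i'$ is even. This gives (2).

Let $\beta_\pm$ be the pullbacks of $\langle\ ,\ \rangle$ under the specializations $t=\pm1$. Then

$$2^{j+1}(\beta+\beta^t)=(\beta_++\beta_+^t)-(\beta_-+\beta_-^t).$$

By Lemma 5.3 we get $2^{j+2}\mathcal P_\beta=2(\mathcal P_{\beta_+}-\mathcal P_{\beta_-})$. Lemma 5.2 now gives (3) with $c_1=c+j+2$. ∎

## 6. Proof of Theorem 1.3

We shall construct an approximation which contradicts Proposition 5.1 (3). Fix

$$K\ge\max\bigl(c_1+4,\ D(c+1)\bigr),$$

and take the data of Proposition 5.1 for this $K$. Choose $k\in\{K+1,K+2\}$ such that $(-1)^{k-1}=\omega$. Let $r$ be a large integer. In this Section, implied constants do not depend on $r$.

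Apply the construction (4.3) to $S_1$, $M_1$, $\alpha_1$ and $\mathcal E$. Write $S'=S^{(r)}$, $M=M_1\otimes\Lambda$ and $\alpha=\alpha^{(r)}$. Thus $|S'|=O(r)$.

Conjugation of values is an involution of $\Lambda$, which sends $x_i$ to $-\zeta^{-1}x_i$. We extend $\beta$ to an equivariant sesquilinear form on $M$ with values in $(\Lambda/\varpi^N)(1)$.

Let $\mathfrak a\subset\Lambda$ be the ideal generated by $\varpi^K$ and the $x_I$ with $|I|\ge K$. The module $A=M/\mathfrak aM$ is free over $\mathcal O/\varpi^K$, of rank $O(r^{K-1})$.

**The symbols.** Write

$$\beta(\alpha\cup\alpha)\equiv\sum_Ix_Iz_I\pmod\varpi,$$

where the $z_I$ are $2$-cocycles of $G_{S'}$ with values in $\mu_\ell$. By (4.3), $z_I$ is locally trivial when $I\ne\emptyset$. The ring of $S'$-integers has trivial class group, so a locally trivial class in $H^2(G_{S'},\mu_\ell)$ is zero. Hence $z_I=\delta\eta_I$ for a $1$-cochain $\eta_I$ of $G_{S'}$. Let $\eta=(\eta_I)_{|I|=k}$. After identifying $\mu_\ell$ with $\mathbb F_\ell$, this takes values in a vector space $Y$ of dimension $\binom rk$.

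Let $\mathcal N\subset\mathcal G$ be the subgroup which acts trivially on $M$, on $T/\varpi^2T$ and on $\mu_{\ell^2}$. On $\mathcal N$ the cocycle $\alpha$ is a homomorphism. So $\alpha$ vanishes on the commutator subgroup $[\mathcal N,\mathcal N]$, and $\eta$ is a homomorphism there.

**Lemma 6.1.** *The map $\eta:[\mathcal N,\mathcal N]\to Y$ is surjective.*

*Proof.* Let $\sigma_i$ be an inertia element at a place of one of the pairs of $\chi_i$, with $\chi_i(\sigma_i)=1$. It acts on $M$ as the scalar $1+x_i$, and it acts trivially on $T$ and $\mu_{\ell^2}$. By (4.3) we have $\alpha(\sigma_i)\in x_i\mathfrak JM$. So for every $g\in\mathcal G$, the commutator $[\sigma_i,g]$ lies in $\mathcal N$, and

$$\alpha([\sigma_i,g])=x_i\alpha(g)-(g-1)\alpha(\sigma_i)\in x_i\bigl(\alpha_1(g)+\mathfrak JM\bigr).$$

If $g\in\mathcal N$, the same formula gives $\alpha([\sigma_i,g])=x_i\alpha(g)$.

By Proposition 5.1 there are $g,g'\in\mathcal G$ such that

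$$\beta(\alpha_1(g),\alpha_1(g'))+\omega\,\beta(\alpha_1(g'),\alpha_1(g))\not\equiv0\pmod\varpi.\tag{6.1}$$

Let $|I|=k$, and write $I=I'\cup\{j\}$ with $|I'|=k-1$. Taking repeated commutators, we obtain $n_1,n_2\in\mathcal N$ with

$$\alpha(n_1)\in x_{I'}\bigl(\alpha_1(g)+\mathfrak JM\bigr),\qquad\alpha(n_2)\in x_j\bigl(\alpha_1(g')+\mathfrak JM\bigr).$$

For $|J|=k$ we have $\eta_J([n_1,n_2])=z_J(n_2,n_1)-z_J(n_1,n_2)$. This is the coefficient of $x_J$ in

$$\beta(\alpha(n_2),\alpha(n_1))-\beta(\alpha(n_1),\alpha(n_2))\pmod\varpi.$$

Modulo $\varpi$, conjugation changes the sign of each $x_i$, and $x_I\mathfrak J$ is spanned by monomials of degree greater than $k$. So this coefficient is zero for $J\ne I$. For $J=I$ it is the left side of (6.1), because $(-1)^{k-1}=\omega$. ∎

**The last set of pairs.** We now construct pairs adapted to $(S',A)$, using

$$\mathfrak M=\mathbb F_\ell\oplus\bar T\oplus\bar T^\vee\oplus\bar A\oplus\bar A^\vee.$$

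The group $\mathcal G$ acts on $\mathfrak M$ through the product of a finite group independent of $r$ and a group of units of the commutative ring $\Lambda/(\mathfrak a,\varpi)$. Hence $\dim\mathcal R=O(r^{K-1})$.

We take the $y_j$ in $[\mathcal N,\mathcal N]$. They fix $L'$, since $\mathcal N$ fixes $L$. We take $\Omega$ so large that $\alpha$, $\eta$ and the action on $M$ factor through it.

Let $\gamma$ be a pair whose places have Frobenius elements $\sigma_0y$ and $\sigma_0y'$. At these places $\alpha$ vanishes, and $\eta$ is an unramified homomorphism, with values $\eta(\sigma_0)+\eta(y)$ and $\eta(\sigma_0)+\eta(y')$ at Frobenius. For $|I|=k$ put

$$\mathcal Q_{\gamma,I}=\int(\chi_\gamma\cup z_I,\,0).$$

Since $\chi_\gamma\cup z_I=-\delta(\chi_\gamma\cup\eta_I)$, we have $\mathcal Q_{\gamma,I}=\sum_{v\in\gamma}\operatorname{inv}_v(\chi_\gamma\cup\eta_I)$. By Lemma 3.1 (2), the vector $\mathcal Q_\gamma=(\mathcal Q_{\gamma,I})_I\in Y$ is therefore a nonzero scalar multiple of $\eta(y)-\eta(y')$.

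Suppose that some pairs have been chosen, and that the span of their vectors $\mathcal Q_\gamma$ has a complement of dimension greater than $\dim\mathcal R$. By Lemma 6.1 we can choose $y_1,\dots,y_{|\mathcal R|+1}$ such that the $\eta(y_j)$ are distinct elements of this complement. The next pair then has its vector outside the span. In this way we obtain a set $\Gamma$ of pairs such that

$$|\Gamma|=\binom rk-\dim\mathcal R\gg r^k,\qquad\text{the vectors $\mathcal Q_\gamma$ $(\gamma\in\Gamma)$ are linearly independent.}\tag{6.2}$$

Let $\Sigma$ be the union of $S'$ and these pairs.

**Choice of the twist.** For $e'\in\{0,1\}^\Gamma$ we impose two sets of equations.

First, apply Proposition 4.1 (2) to the module $A$ and the cocycles

$$z_{e'}=-(\delta_{e'}\alpha,0)=-\varpi\,([\chi_{e'}]\cup\alpha,0),$$

and require that $\tau(e')=0$. The module $\bar A$ has a filtration with $O(r^{K-1})$ graded pieces isomorphic to $\bar M_1$. By (2.1), $\dim H^2_c(S',\bar M_1)=O(r)$. So $\tau$ has $O(r^K)$ components.

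Second, let $f(e,e')$ be the matrix of Proposition 4.1 (1) for $(S_0,T)$ and all the pairs now in use. Here $e$ denotes the $O(r)$ variables of the earlier pairs. Require that

$$f(e,e')\equiv f(e,0)\pmod{\varpi^{c+1}}\quad\text{for all }e.$$

Expanding in monomials in $e$, we see that this amounts to $O(r^{D(c+1)})$ equations in $e'$.

Altogether we have $O(r^K)$ equations, whose moduli and degrees are bounded independently of $r$. They hold at $e'=0$. Since $k>K$, Lemma 2.1 (2) and (6.2) give a solution $e'\ne0$ when $r$ is large. Put $\chi=\chi_{e'}$. By Lemma 4.2,

$$\chi'+\sum_{i=1}^re_i\chi_i+\chi\quad\text{is good for all }\chi'\in\mathcal E\text{ and all }e\in\{0,1\}^r.\tag{6.3}$$

**The contradiction.** Since $\tau(e')=0$, Proposition 4.1 (2) gives a cochain over $A$ whose coboundary is $z_{e'}$. Lift it to a cochain $(\varpi\xi,(w_v))$ over $M$, with $w_v=\varpi w_v'$ for $v\in S'$. Put

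$$\alpha'=\alpha+\varpi\xi,\qquad a_v=\alpha|_{G_v}+\delta_{e'}w_v,\qquad\Delta=\bigl(\delta_{e'}\alpha',\,(\alpha'|_{G_v}-a_v)\bigr).$$

Then $\Delta$ takes values in $\mathfrak aM$. So $\beta(\Delta\cup\alpha')$ is a cocycle modulo $\mathfrak a^2$, and we may define

$$\mathcal P=\int\beta(\Delta\cup\alpha')\in\Lambda/\mathfrak a^2.$$

Represent it by $\sum_Ip_Ix_I\in\Lambda$. We compute $p_I$ modulo $\varpi^2$ in two ways, for $|I|=k$.

All values of elements of $\mathfrak a$ are divisible by $\varpi^K$. So at each point $e\in\{0,1\}^r$, the data $(\alpha',a_v)$ specialize to an approximation for $\sum e_i\chi_i+\chi$, and $\mathcal P$ specializes to its invariant $\mathcal P_\beta$. By (6.3) and Proposition 5.1 (3), all values of $\sum p_Ix_I$ are divisible by $\varpi^{2K-c_1}$. Now $\varpi^{|I|}p_I$ is an alternating sum of these values, and $2K-c_1-k\ge2$. Therefore

$$p_I\equiv0\pmod{\varpi^2}\qquad(|I|=k).\tag{6.4}$$

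For the same reason, the coefficient of $x_I$ in any element of $\mathfrak a^2$ is divisible by $\varpi^2$ when $|I|=k$.

On the other hand, let us compute the cochain $\beta(\Delta\cup\alpha')$ modulo $\varpi^2$. The global component of $\Delta$ is $\varpi([\chi]\cup\alpha+\delta_{e'}\xi)$. Its component at $v\in S'$ is $\varpi(\xi-\delta w'_v)$. At a place of a pair in $\Gamma$, the cocycle $\alpha$ vanishes, and both $\Delta$ and $\alpha'$ are divisible by $\varpi$. Setting $w_v'=0$ at those places, we find that

$$\beta(\Delta\cup\alpha')\equiv\varpi\,\bigl(\chi\cup\beta(\alpha\cup\alpha),\,0\bigr)+\varpi\,\delta\bigl(\beta(\xi\cup\alpha),\,(\beta(w'_v\cup\alpha))\bigr)\pmod{\varpi^2}.$$

Integrating, and taking the coefficient of $x_I$, we obtain

$$p_I\equiv\varpi\sum_{\gamma\in\Gamma}e'_\gamma\,\mathcal Q_{\gamma,I}\pmod{\varpi^2}\qquad(|I|=k).$$

By (6.4), this means that $\sum e'_\gamma\mathcal Q_\gamma=0$. Since $e'\ne0$, this contradicts (6.2). Theorem 1.3 is proved. ∎

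## 7. Nonvanishing of L-functions and of Bessel Periods

We now prove Theorems 1.1 and 1.2. Choose a prime $\ell\ne p$ dividing $d$, and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. After shifting the $s_i$, we may assume that each $\pi_i$ has central character of finite order. By Lafforgue's theorem ([La], VI.9, VII.5 and VII.6), $\pi_i$ corresponds to an absolutely irreducible $\ell$-adic representation which is pure of weight $0$, and the correspondence preserves the local factors of all twists.

Choose a place $v_0\notin S$ at which all the $\pi_i$ are unramified, and whose norm is congruent to $1$ modulo the prime-to-$p$ part of $d$. The Grunwald–Wang theorem has no exceptional case for function fields ([NSW], Section 9.2). So there is an admissible character $\chi^\circ$ whose restriction to the inertia group at $v_0$ has order $d$. Choose $\sigma_0$ in that inertia group with $\chi^\circ(\sigma_0)=\zeta$.

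For every $\chi:\mathcal G\to\mathbb Z/\ell$ which is trivial at the places of $S\cup\{v_0\}$, the character $\chi^\circ\zeta^\chi$ is admissible and ramified at $v_0$. There are infinitely many choices of $v_0$. It is therefore enough to find one such $\chi$ with the required property.

By the theorems of Grothendieck and Deligne [De], $L(s,\pi_i\otimes\chi^\circ\zeta^\chi)$ is a polynomial in $q^{-s}$, and its inverse roots are $\ell$-adic units of complex absolute value $q^{1/2}$. So we may discard the indices $i$ for which $q^{s_i}$ is not such a number. For each remaining index there is an absolutely irreducible representation $V_i$, over a finite extension $E$ of $E_0$, such that

$$L(s,V_i(\chi))=L(s+s_i,\pi_i\otimes\chi^\circ\zeta^\chi).$$

Both $V_i$ and $V_i^*$ are pure of weight $-1$. By [De], 1.8.1, the Frobenius eigenvalues on their inertia invariants have weight at most $-1$, and the same is true for their twists. Thus (1.1) holds, and (1.2) holds by construction.

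Let $\Sigma$ contain the ramified places of $V_i(\chi)$, and let $\Phi$ be the geometric Frobenius acting on

$$\mathcal H=H^1_c\bigl(U_{\overline{\mathbb F}_q},V_i(\chi)\bigr),$$

where $U$ is the complement of $\Sigma$ in the curve. The other geometric cohomology groups with compact supports vanish, because $\sigma_0$ acts as $\zeta$. The Euler factors at $\Sigma$ are finite and nonzero at $s=0$. Hence the order of $L(s,V_i(\chi))$ at $s=0$ is the dimension of the generalized eigenspace of $\Phi$ for the eigenvalue $1$. Moreover

$$H^1_c(\Sigma,V_i(\chi))=\ker(\Phi-1),\qquad H^2_c(\Sigma,V_i(\chi))=\operatorname{coker}(\Phi-1).$$

By duality, $H^1(G_\Sigma,V_i(\chi))$ and $H^1(G_\Sigma,V_i(\chi)^*)$ therefore have the same dimension over $E$, say $h_i$. Each of their classes has a unique representative which vanishes at $\sigma_0$, and we always use that one.

Let $V_i'=V_i\otimes E[X]/(X^2)$, where $\mathcal G$ acts on the second factor through the constant field, with $\Phi$ acting as $1+X$. Apply Theorem 1.3 to

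$$V=\bigoplus_i(V_i\oplus V_i'),$$

regarded as a representation over $E_0$, and to the set $S\cup\{v_0\}$. Fix a minimizing character $\chi$. We may multiply $a$ by any element of $E$, so the conclusion of Theorem 1.3 holds for the $E$-valued pairing on each summand.

Suppose that $h_i>0$, and let $a$ and $b$ be nonzero cocycles in $V_i(\chi)$ and $V_i(\chi)^*$. The span of the values of a cocycle is a subrepresentation, so the values of $a$ and $b$ span these two spaces. If $\ell$ is odd, this contradicts Theorem 1.3.

If $\ell=2$, Theorem 1.3 says that the values of $(a,b)$ span an isotropic subspace of $V_i(\chi)\oplus V_i(\chi)^*$ for the natural symmetric form. This subspace maps onto both summands, and it has at most half the total dimension. It is therefore the graph of an isomorphism $j:V_i(\chi)\to V_i(\chi)^*$. Isotropy means that $j$ comes from an alternating form, and we have $b=j\circ a$.

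If $d>2$, no such $j$ exists, since the inertia group at $v_0$ acts through a scalar character of order $d$. So all the $h_i$ vanish when $d>2$. This proves Theorem 1.1.

Now let $d=2$. We have shown that $h_i=0$ unless $(\pi_i,s_i)$ is symplectic. In the symplectic case $j$ is unique up to a scalar, so every $b$ is a multiple of $j\circ a$ for one fixed $a$ and $j$. Hence $h_i\le1$. It remains to exclude a Jordan block of $\Phi$ at the eigenvalue $1$.

Let $(\ ,\ )$ be the alternating form on $V_i(\chi)$. Then

$$\Theta(u+Xu_1,\ u'+Xu_1')=(u_1,u')-(u,u_1')$$

is a nondegenerate equivariant form on $V'_i(\chi)$, and it is symmetric.

The group $H^1_c(\Sigma,V_i'(\chi))$ is the kernel of $(1+X)\Phi-1$ on $\mathcal H\otimes E[X]/(X^2)$. Its image in $\mathcal H$ is $\ker(\Phi-1)\cap\operatorname{im}(\Phi-1)$. If this intersection is nonzero, there is a cocycle $a$ in $V_i'(\chi)$ whose image in $V_i(\chi)$ is nonzero. Apply Theorem 1.3 to $a$ and the cocycle $b=\Theta(\,\cdot\,,a)$. It shows that the values of $a$ span a subrepresentation which is isotropic for $\Theta$. This subrepresentation maps onto $V_i(\chi)$, and hence isomorphically.

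So the extension $V_i'(\chi)\to V_i(\chi)$ splits. A splitting gives an endomorphism $\theta$ of $V_i(\chi)$ such that $g\theta g^{-1}-\theta$ is a nonzero scalar when $g\in\mathcal G$ lies above $\Phi$. Taking traces gives a contradiction.

Thus the order of vanishing equals $h_i$, and it is at most one. The sign of the functional equation determines its parity. This proves Theorem 1.2. ∎

Corollary 1.4 is the case $m=1$ of Theorem 1.2. By [BFF], Theorem 6.1, the product occurring in it, with $w=n(s-1/2)+1/2$, agrees at all good places with the Euler product of the Bessel period of the Eisenstein series on $SO(2n+1)$ induced from $\pi$, taken along the torus attached to $\eta$. So over a function field, for every $n$ and at every point, the only zeros shared by all these Euler products are those of $L(w,\pi)$ and those forced by the root number.

For Corollary 1.5, the rational $2$-adic Tate module of $A$ is absolutely irreducible by Zarhin's theorem [Za], and a polarization makes it symplectic. By [La] it corresponds to a cuspidal representation, to which Theorem 1.2 applies. If some twist has root number $+1$, we take its character as $\chi_0$ and include the places of bad reduction in $S$. An abelian variety over $F$ whose L-function is nonzero at the center satisfies the full conjecture of Birch and Swinnerton-Dyer, by Kato and Trihan [KT]. ∎

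## References

[BR] L. Barthel and D. Ramakrishnan, A nonvanishing result for twists of L-functions of GL(n), Duke Math. J. 74 (1994).

[BFF] D. Bump, S. Friedberg and M. Furusawa, Explicit formulas for the Waldspurger and Bessel models, Israel J. Math. 102 (1997).

[BFH1] D. Bump, S. Friedberg and J. Hoffstein, Eisenstein series on the metaplectic group and nonvanishing theorems for automorphic L-functions and their derivatives, Ann. of Math. 131 (1990).

[BFH2] D. Bump, S. Friedberg and J. Hoffstein, Sums of twisted GL(3) automorphic L-functions, in *Contributions to Automorphic Forms, Geometry, and Number Theory*, Johns Hopkins Univ. Press, 2004.

[BT] A. Burungale and Y. Tian, A rank-zero 2-converse to the Gross–Zagier and Kolyvagin theorem for elliptic curves with abelian two-division field, arXiv:2611.11566.

[CFH] G. Chinta, S. Friedberg and J. Hoffstein, Asymptotics for sums of twisted L-functions and applications, in *Automorphic Representations, L-functions and Applications*, de Gruyter, 2005.

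[De] P. Deligne, La conjecture de Weil II, Publ. Math. IHÉS 52 (1980).

[EL] J. Ellenberg and A. Landesman, Homological stability for generalized Hurwitz spaces and Selmer groups in quadratic twist families over function fields, arXiv:2310.16286.

[FF] B. Fisher and S. Friedberg, Sums of twisted GL(2) L-functions over function fields, Duke Math. J. 117 (2003).

[Fl] M. Flach, A generalisation of the Cassels–Tate pairing, J. Reine Angew. Math. 412 (1990).

[FH] S. Friedberg and J. Hoffstein, Nonvanishing theorems for automorphic L-functions on GL(2), Ann. of Math. 142 (1995).

[HK] J. Hoffstein and A. Kontorovich, The first non-vanishing quadratic twist of an automorphic L-series, arXiv:1008.0839.

[KT] K. Kato and F. Trihan, On the conjectures of Birch and Swinnerton-Dyer in characteristic p > 0, Invent. Math. 153 (2003).

[KPS] P. Koymans, C. Pagano and M. Shusterman, Chowla's non-vanishing conjecture over $\mathbb F_q(T)$, arXiv:2609.11855.

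[KN] D. Kriz and A. C. Nordentoft, Horizontal p-adic L-functions, arXiv:2310.20678.

[La] L. Lafforgue, Chtoucas de Drinfeld et correspondance de Langlands, Invent. Math. 147 (2002).

[LL] A. Landesman and I. Levy, The stable homology of Hurwitz modules and applications, arXiv:2510.02068.

[Lu] W. Luo, Nonvanishing of L-functions for $GL(n,\mathbb A_{\mathbb Q})$, Duke Math. J. 128 (2005).

[Mi] J. S. Milne, *Arithmetic Duality Theorems*, second edition, 2006.

[Ne] J. Nekovář, Selmer complexes, Astérisque 310 (2006).

[NSW] J. Neukirch, A. Schmidt and K. Wingberg, *Cohomology of Number Fields*, second edition, Springer, 2008.

[OA] OpenAI, Goldfeld's analytic density conjecture and the 2-converse for elliptic curves, preprint, 2026.

[RY] M. Radziwiłł and L. Yang, Non-vanishing of twists of $GL_4(\mathbb A_{\mathbb Q})$ L-functions, arXiv:2304.09171.

[Sm] A. Smith, The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II, J. Amer. Math. Soc. 39 (2026).

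[Ul] D. Ulmer, Geometric non-vanishing, Invent. Math. 159 (2005).

[Wa] J.-L. Waldspurger, Correspondances de Shimura et quaternions, Forum Math. 3 (1991).

[Za] Yu. G. Zarhin, Endomorphisms of abelian varieties over fields of finite characteristic, Izv. Akad. Nauk SSSR Ser. Mat. 39 (1975).
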